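\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\Bcs}{B_{\bc,\bs}}
\newcommand{\Bmin}{B^{\min}}
\newcommand{\Bmax}{B^{\max}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\Oint}{\mathcal{O}_{\mathrm{int}}}
\newcommand{\Rm}{\mathscr{R}}
\newcommand{\Km}{\mathscr{K}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Ins}{I_{\mathrm{ns}}}
\newcommand{\Ieq}{I_{\mathrm{eq}}}
\newcommand{\id}{\mathrm{id}}
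\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hght}{ht}

\title[Classification of universal K-matrices]{Quantum symmetric pairs and the classification of universal K-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gfrak$ be a complex semisimple Lie algebra. Kolb proved that quantum symmetric pair coideal subalgebras of $U_q(\gfrak)$ give rise to braided module categories. We prove the converse. We determine all universal K-matrices for $U_q(\gfrak)$, and all right coideal subalgebras whose category of modules is braided, in terms of generalized Satake diagrams and explicit parameters. We also show that every invertible solution of the constant reflection equation on a faithful finite dimensional module comes from a universal K-matrix. This settles a conjecture of Regelskis and Vlaar.
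\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be the simply connected form of the quantized enveloping algebra of a finite dimensional complex semisimple Lie algebra $\gfrak$. Its finite dimensional modules of type 1 form a category $\Oint$ which is braided by the universal R-matrix $\Rm$. The modules over a right coideal subalgebra $B\subseteq U$ form a module category over $\Oint$, and one may ask when this module category is braided in the sense of A.~Brochier \cite{Bro13}. A braiding produces linear maps $k:V\to V'$ between objects of $\Oint$ which satisfy the constant reflection equation
\begin{align}\label{eq:RE}
  \Rm_{21}\,k_2\,\Rm\,k_1=k_1\,\Rm_{21}\,k_2\,\Rm\;:\;V\ot V\to V'\ot V'.
\end{align}
For $V'=V$ this is the ordinary reflection equation. If $V'$ is the twist of $V$ by a diagram automorphism, it is the twisted one.

The known examples come from G.~Letzter's quantum symmetric pair coideal subalgebras $\Bcs$ \cite{Let99}, \cite{Kol14}. These depend on a Satake diagram $(X,\tau)$ and on parameters $\bc,\bs$. Building on \cite{BW18}, M.~Balagovi\'c and S.~Kolb constructed a universal K-matrix for $\Bcs$ under certain conditions on the parameters \cite{BK19}. Let $\tau_0$ be the opposition involution of the Dynkin diagram. Under the same conditions, the main result of \cite[Theorem I]{Kol20} says that the finite dimensional $\Bcs$-modules form a braided module category over the equivariantization of $\Oint$ by $\tau\tau_0$. V.~Regelskis and B.~Vlaar extended these results to generalized Satake diagrams \cite{RV20}. A.~Appel and B.~Vlaar removed the extra conditions on the parameters and treated Kac--Moody algebras \cite{AV22}, \cite{AV25}.

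These are existence results. Regelskis and Vlaar conjectured in \cite[Section 1.1]{RV20} that there are no further examples, in the following two senses:
\begin{enumerate}
\item[(i)] Every invertible solution of the reflection equation in the vector representation is proportional to the value of a universal K-matrix for a generalized Satake diagram.
\item[(ii)] Every quasitriangular coideal subalgebra comes from a generalized Satake diagram.
\end{enumerate}
They also predicted which parameters occur. Their evidence was A.~Mudrov's solution of the reflection equation for the vector representation in type $A$ \cite{Mud02}, together with computations for vector representations of dimension at most $9$. For the twisted equation of general linear type see also \cite{AM26}.

We call $(X,\tau,\bc,\bs)$ an admissible datum if $(X,\tau)$ is a generalized Satake diagram and the parameters satisfy the predicted conditions, see Definition \ref{def:adm}. Let $U^0_\Theta$ be the Cartan part of $\Bcs$. To each admissible datum we attach a coideal subalgebra $\Bcs^{\min}$ with $\Bcs^{\min}U^0_\Theta=\Bcs$. Our first result turns Kolb's theorem into an equivalence.

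\medskip
\noindent{\bf Theorem I} (Theorem \ref{thm:braided}) \textit{Let $B\subseteq U$ be a right coideal subalgebra and let $\Gamma$ be a group of diagram automorphisms. The category of all $B$-modules admits a braiding over the equivariantization $\Oint^\Gamma$ if and only if
\begin{align*}
 \Bcs^{\min}\subseteq B\subseteq\Bcs\qquad\text{and}\qquad \tau\tau_0\in\Gamma
\end{align*}
for some admissible datum $(X,\tau,\bc,\bs)$. In this case the datum is unique, one has $BU^0_\Theta=\Bcs$, and the number of braidings is the order of the fundamental group $P/Q$.}
\medskip

The equivariantization in \cite{Kol20} is also necessary for finite dimensional modules: the finite dimensional $\Bcs$-modules admit a braiding over $\Oint^\Gamma$ only if $\tau\tau_0\in\Gamma$. Theorem I rests on the following classification, which goes beyond (i) in that the module is not required to be the vector representation, or even to be simple.

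\medskip
\noindent{\bf Theorem II} (Theorem \ref{thm:class}) \textit{The universal K-matrices for $U$, twisted by arbitrary diagram automorphisms and taken up to multiplication by characters of $P/Q$, are in bijection with the admissible data. If $V,V'\in\Oint$ and $V$ is faithful, then the invertible solutions $k:V\to V'$ of \eqref{eq:RE} are exactly the maps $\psi\circ\cK_V$, where $\cK$ is a universal K-matrix and $\psi$ is an isomorphism of $U$-modules.}
\medskip

For simple $\gfrak$, faithfulness only excludes sums of trivial modules. Theorems I and II prove (i) and (ii), including the predicted parameters. Part (ii) has to be read up to the Cartan part $U^0_\Theta$, see Remark \ref{rem:scope}.

The proof starts from the coideal subalgebra generated by the matrix coefficients of $\Rm_{21}k_2\Rm$, a construction studied in \cite{KS09}. If $(\mu,\nu)$ is a minimal pair of weights at which $k$ has a nonzero entry, then the corresponding matrix coefficient is a multiple of $K_{-\mu-\nu}$. Hence $k$ commutes with $K_{-\mu-\nu}$, and this forces $\mu=\Theta\nu$ for a single orthogonal involution $\Theta$. The neighbouring matrix coefficients then give the Satake diagram and the generators of $\Bcs$. No case-by-case analysis of Dynkin diagrams is needed.

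We do not reprove the existence of a K-matrix for one choice of parameters per diagram, which we quote as Theorem \ref{thm:BK}. The other parameters are reached by twisting with characters, a known device, see \cite{DNTY19}, \cite{KY26}. Our arguments with bases and presentations of $\Bcs$ follow \cite[Section 7]{Let03} and \cite[Sections 6, 7]{Kol14}. For the known K-matrices, the maximality of $\Bcs$ in Proposition \ref{prop:basis} was proved by a different method in \cite{AV25}.

The paper has three further sections. Section \ref{sec:prelim} attaches coideal subalgebras to solutions of \eqref{eq:RE}. Section \ref{sec:type} extracts an admissible datum from an invertible solution. In Section \ref{sec:class} we realize all admissible data and prove Theorems I and II.

\section{Coideal subalgebras and the reflection equation}\label{sec:prelim}
This section fixes notation and collects the formal properties of the reflection equation. Our conventions for quantum groups are those of \cite{Kol20}.

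\subsection{Quantum group notation}
Let $\alpha_i$ and $\varpi_i$, $i\in I$, be the simple roots and fundamental weights of $\gfrak$, and let $(a_{ij})$ be the Cartan matrix. We write $Q\subseteq P$ for the root and weight lattices, $Q^+=\sum_i\mathbb{N}_0\alpha_i$, and $\mu\ge\nu$ if $\mu-\nu\in Q^+$. The height $\hght$ is extended linearly to $\Q P$. The invariant form is normalized by $(\alpha,\alpha)=2$ for the short roots of each simple ideal. The longest element of the Weyl group is $w_0=-\tau_0$.

Let $q$ be an indeterminate and choose $d$ with $(P,P)\subseteq\frac1d\mathbb{Z}$. We work over any algebraically closed field $\F\supseteq\Q(q^{1/d})$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[n]_i=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$. The Hopf algebra $U$ has generators $E_i,F_i$ and $K_\lambda$ for $\lambda\in P$. With $K_i=K_{\alpha_i}$ the coproduct is
\begin{align*}
 \Delta(E_i)=E_i\ot1+K_i\ot E_i,\quad \Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i,\quad \Delta(K_\lambda)=K_\lambda\ot K_\lambda .
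\end{align*}
The subalgebras $U^+,U^-,U^0$ have their usual meaning, $\varepsilon$ is the counit, and $T_i$ is the automorphism $T''_{i,1}$ of \cite{Lus94}. For $X\subseteq I$ let $\cM_X$ be generated by $E_j,F_j,K_j^{\pm1}$ with $j\in X$. We put $\cM_X^+=\cM_X\cap U^+$ and $Q_X=\sum_{j\in X}\mathbb{Z}\alpha_j$, and we write $w_X$ for the longest element of the parabolic subgroup for $X$.

The universal R-matrix is
\begin{align*}
 \Rm=\Big(\sum_a\sE_a\ot\sF_a\Big)\kappa^-,
\end{align*}
where $\kappa^-$ acts on $V_\mu\ot W_\nu$ as $q^{-(\mu,\nu)}$. Here $\{\sE_a\}$ and $\{\sF_a\}$ are bases of $U^+$ and $U^-$, with $\sE_a$ of weight $|a|\in Q^+$ and $\sF_a$ of weight $-|a|$. The first terms of the sum are $1\ot1-\sum_i(q_i-q_i^{-1})E_i\ot F_i$.

We call $V\in\Oint$ \emph{faithful} if its weights span $\Q P$. In this case, as for $\gfrak$, every simple module with weights in $Q$ occurs in a tensor power of $V$. This has two consequences. For every $j\in I$, some $V^{\ot n}$ has a lowest weight vector of weight $-N\varpi_j$ with $N>0$. Moreover, $U$ acts faithfully on $\bigoplus_{n\ge1}V^{\ot n}$, by the proof of \cite[Proposition 5.11]{Jan96}.

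For a diagram automorphism $\sigma$ let $V^\sigma$ be the space $V$ with $u\in U$ acting as $\sigma(u)$.

\subsection{Admissible data}
Let $X\subseteq I$, and let $\tau$ be a diagram automorphism with $\tau^2=\id$ and $\alpha_{\tau(j)}=-w_X\alpha_j$ for all $j\in X$. Put $\Theta=-w_X\tau$. Let $P^\Theta$ be the lattice of fixed weights and let $U^0_\Theta$ be the span of the $K_\lambda$ with $\lambda\in P^\Theta$. For $\bc\in(\F^\times)^{I\setminus X}$ and $\bs\in\F^{I\setminus X}$ let $\Bcs$ be the subalgebra generated by $\cM_X$, $U^0_\Theta$ and the elements
\begin{align}\label{eq:Bi}
 B_i=F_i+c_i\,T_{w_X}(E_{\tau(i)})K_i^{-1}+s_iK_i^{-1},\qquad i\in I\setminus X.
\end{align}
For $j\in X$ we put $B_j=F_j$ and $s_j=0$. Define
\begin{align*}
 \Ins=\{i\mid\Theta\alpha_i=-\alpha_i\},\qquad
 \Ieq=\{i\notin X\mid \Theta\alpha_i=-\alpha_{\tau(i)},\ a_{i\tau(i)}=0\}.
\end{align*}

\begin{defi}\label{def:adm}
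The datum $(X,\tau,\bc,\bs)$ is admissible if the following hold.
\begin{enumerate}
\item[(A1)] There is no $i\in I\setminus X$ with $\tau(i)=i$ such that the union of the components of $X$ adjacent to $i$ is a single node $j$ with $a_{ij}=a_{ji}=-1$.
\item[(A2)] $c_i=c_{\tau(i)}$ for all $i\in\Ieq$.
\item[(A3)] $s_i=0$ for all $i\notin\Ins$.
\item[(A4)] If $i,j\in\Ins$, $a_{ij}$ is odd and $s_j\neq0$, then
$(q_i-q_i^{-1})^2s_i^2=-(q_i^r+2+q_i^{-r})q_ic_i$ for some odd $r$ with $1\le r\le-a_{ij}$.
\end{enumerate}
\end{defi}

Condition (A1) says that $(X,\tau)$ is a generalized Satake diagram. Up to the normalization of $c_i$, conditions (A2)--(A4) are those predicted in \cite[Section 1.1]{RV20}. Condition (A4) goes back to \cite{BB10} and is weaker than the usual condition on $\bs$ in \cite{Kol14}.

For $i\neq j$ let $S_{ij}(x_i,x_j)$ be the quantum Serre polynomial. It has weight $\lambda_{ij}=(1-a_{ij})\alpha_i+\alpha_j$ if $x_l$ is given the weight $\alpha_l$. For distinct $i,j\in\Ins$ consider the commutative polynomial
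\begin{align*}
 (x-y)^{e}\prod_{r}\big(x^2+y^2-(q_i^r+q_i^{-r})xy-[r]_i^2q_ic_i\big).
\end{align*}
Here $r$ runs over the integers $1\le r\le -a_{ij}$ with $r\equiv a_{ij}\bmod 2$, and $e=1$ or $e=0$ according as $a_{ij}$ is even or odd. Let $p_{ij}(x_i,x_j)$ be obtained by replacing each monomial $x^my^n$ by $x_i^mx_jx_i^n$. Then $p_{ij}-S_{ij}$ is a combination of words of weight $<\lambda_{ij}$. The known relations for split rank two, see \cite[Section 7]{Let03} and \cite[Section 3.2]{BK15}, read in factorized form
\begin{align}\label{eq:iSerre}
 p_{ij}\big(F_i+c_iE_iK_i^{-1},\,F_j+c_jE_jK_j^{-1}\big)=0 .
\end{align}
Putting $x=y=s_i$ shows that (A4) holds if and only if $p_{ij}(s_i,s_j)=0$ for all distinct $i,j\in\Ins$.

\subsection{The coideal subalgebras of a solution}
Let $k:V\to V'$ be a linear map between objects of $\Oint$ and put $\Km_k=\Rm_{21}k_2\Rm$. This is an element of $U\ot\Hom(V,V')$. For $v\in V$ and $f\in V'^*$ let $\ell(f,v)\in U$ be its matrix coefficient in the second tensor factor. We say that $f$ has weight $\mu$ if it vanishes on all weight spaces other than $V'_\mu$. If $f$ has weight $\mu$ and $v$ has weight $\nu$, then
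\begin{align}\label{eq:ell}
 \ell(f,v)=\sum_{a,b}f(\sE_a\,k\,\sF_b\,v)\;\sF_aK_{|a|-\mu}\sE_bK_{-\nu}.
\end{align}
The elements $\sF_aK_{|a|-\mu}\sE_bK_{-\nu}$ are linearly independent. Let $C(k)$ be the span of all $\ell(f,v)$. For a second linear map $k':W\to W'$ define
\begin{align*}
 k*k'=\Rm_{21}\,k'_2\,\Rm\,k_1:V\ot W\to V'\ot W'.
\end{align*}
The next lemma contains the computations of \cite[Lemma 2.9]{Kol20}.

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item One has $(\Delta\ot\id)(\Km_k)=\Rm_{32}(\Km_k)_{13}\Rm_{23}$. Hence $C(k)$ is a right coideal.
\item One has $\Km_{k*k'}=\Rm_{32}(\Km_{k'})_{13}\Rm_{23}(\Km_k)_{12}$. Hence $C(k*k')\subseteq C(k')C(k)$.
\item If $k$ commutes with a right coideal $C$, then $\Km_k$ commutes with $\Delta(C)$. If $k'$ also commutes with $C$, then so does $k*k'$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the coproduct formulas for $\Rm$. These formulas and two applications of the Yang--Baxter equation give
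\begin{align*}
 \Km_{k*k'}&=\Rm_{21}\Rm_{31}\Rm_{32}\,k'_3\,\Rm_{23}\,k_2\,\Rm_{13}\Rm_{12}
 =\Rm_{32}\Rm_{31}\,k'_3\,\Rm_{21}\Rm_{23}\Rm_{13}\,k_2\,\Rm_{12}\\
 &=\Rm_{32}\Rm_{31}\,k'_3\,\Rm_{13}\Rm_{23}\Rm_{21}\,k_2\,\Rm_{12},
\end{align*}
which is (2). For (3) note that $k_2$ commutes with $\Delta^{\mathrm{op}}(C)\subseteq U\ot C$, that $k_1$ commutes with $\Delta(C)\subseteq C\ot U$, and that $k*k'=\Km_{k'}k_1$.
\end{proof}

Let $\Bmin(k)$ be the subalgebra generated by $C(k)$, and let $\Bmax(k)$ be the sum of all right coideals which commute with $k$. Both are right coideal subalgebras. Equation \eqref{eq:RE} says that $k$ commutes with $C(k)$. Thus $k$ is a solution if and only if $\Bmin(k)\subseteq\Bmax(k)$.

\subsection{Universal K-matrices}
\begin{defi}
Let $\sigma$ be a diagram automorphism of any order. A universal K-matrix with twist $\sigma$ is a family of linear maps $\cK_V:V\to V^\sigma$, natural in $V\in\Oint$, such that $\cK_\one=1$ on the trivial module and $\cK_{V\ot W}=\cK_V*\cK_W$ for all $V,W$.
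\end{defi}

\begin{lem}\label{lem:univ}
Each $\cK_V$ is an invertible solution of \eqref{eq:RE}.
\end{lem}
\begin{proof}
Equation \eqref{eq:RE} says that $\cK_{V\ot V}$ commutes with the braiding of $V\ot V$, which holds by naturality. Naturality also gives $\mathrm{ev}\circ\cK_{V^*\ot V}=\mathrm{ev}$ for the evaluation $V^*\ot V\to\one$. If $\cK_{V^*}f=0$, then $\cK_{V^*\ot V}(f\ot v)=0$ and hence $f(v)=0$ for all $v\in V$. So $\cK_{V^*}$ is injective, and every object of $\Oint$ is a dual.
\end{proof}

Let $\Bmin(\cK)$ be the subalgebra generated by all $C(\cK_V)$, and put $\Bmax(\cK)=\bigcap_V\Bmax(\cK_V)$. A right coideal subalgebra $B$ is quasitriangular with K-matrix $\cK$, in the sense of \cite[Section 2.3]{Kol20} and \cite{RV20}, precisely if $\Bmin(\cK)\subseteq B\subseteq\Bmax(\cK)$.

\section{The type of an invertible solution}\label{sec:type}
Throughout this section $k:V\to V'$ is an invertible solution of \eqref{eq:RE} and $V$ is faithful. We write $B=\Bmax(k)$. Our aim is to show that $B=\Bcs$ for an admissible datum, and that this datum determines $k$ up to a module isomorphism.

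Define $k^{(1)}=k$ and $k^{(n+1)}=k^{(n)}*k$. These maps are invertible. By Lemma \ref{lem:formal} they commute with $B$ and satisfy $C(k^{(n)})\subseteq\Bmin(k)$. We write $k$ also for their direct sum
\begin{align*}
 k:\V=\bigoplus_{n\ge1}V^{\ot n}\longrightarrow\V'=\bigoplus_{n\ge1}V'^{\ot n}.
\end{align*}
Vectors and functionals are always taken in a single tensor power, so \eqref{eq:ell} defines elements $\ell(f,v)\in\Bmin(k)$. Let $\supp k^{(n)}$ be the set of pairs $(\mu,\nu)$ for which the component of $k^{(n)}$ from weight $\nu$ to weight $\mu$ is nonzero. We order pairs componentwise. A nonzero functional $f$ is called \emph{lowest} if $f\circ E_i=0$ for all $i\in I$.

\subsection{The involution $\Theta$}
The element $K_\lambda$ spans a right coideal. Hence it lies in $B$ if and only if $(\lambda,\mu-\nu)=0$ for all $(\mu,\nu)\in\supp k^{(1)}$. Let $\Theta$ be the orthogonal involution of $\Q P$ whose fixed space is spanned by these $\lambda$. Then
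\begin{align}\label{eq:cartan}
 K_\lambda\in B\iff\lambda\in P^\Theta .
\end{align}
As $k^{(n)}$ commutes with $B$, we obtain
\begin{align}\label{eq:anti}
 \Theta(\mu-\nu)=-(\mu-\nu)\qquad\text{for all }(\mu,\nu)\in\supp k^{(n)}.
\end{align}
Define $U^0_\Theta$ as before, and let $A\subseteq B$ be the subalgebra generated by $\Bmin(k)$ and $U^0_\Theta$. By \eqref{eq:anti} each element \eqref{eq:ell} is an eigenvector for conjugation by the $K_\lambda$ with $\lambda\in P^\Theta$. Hence $A=\Bmin(k)U^0_\Theta$.

\begin{lem}\label{lem:min}
\begin{enumerate}
\item Every minimal element of $\supp k^{(n)}$ has the form $(\Theta\nu,\nu)$.
\item Let $v\in\V$ be a lowest weight vector of weight $\nu$. Then $kv$ has a nonzero component of weight $\Theta\nu$, all its weights are $\ge\Theta\nu$, and $K_{-\nu-\Theta\nu}\in\Bmin(k)$.
\item Let $f$ be a lowest functional of weight $\mu$ on $\V'$. Then $f\circ k$ is nonzero on $\V_{\Theta\mu}$ and vanishes on $\V_\nu$ unless $\nu\ge\Theta\mu$.
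\end{enumerate}
\end{lem}
\begin{proof}
In (1) let $(\mu,\nu)$ be a minimal element. In (2) let $\mu$ be any minimal weight of $kv$. In (3) let $\nu$ be any minimal weight on which $f\circ k$ is nonzero. In each case we obtain $f$ of weight $\mu$ and $v$ of weight $\nu$ such that $f(kv)\neq0$ and only the term $|a|=|b|=0$ survives in \eqref{eq:ell}. Hence $K_{-\mu-\nu}\in\Bmin(k)\subseteq B$, so $\Theta(\mu+\nu)=\mu+\nu$. Together with \eqref{eq:anti} this gives $\mu=\Theta\nu$.
\end{proof}

Applying (2) to the weights $\nu=-N\varpi_j$ shows that $V'$ is faithful as well. So for each $j\in I$ there is a lowest functional of weight $-N\varpi_j$ on $\V'$ for some $N>0$. Define
\begin{align*}
 X=\{i\in I\mid\Theta\alpha_i=\alpha_i\}.
\end{align*}

\begin{lem}\label{lem:X}
One has $\cM_X\subseteq A$. If $i\notin X$, then $\Theta\alpha_i\in-\sum_j\Q_{\ge0}\alpha_j$.
\end{lem}
\begin{proof}
Assume that $(\Theta\alpha_i,\varpi_j)>0$ for some $j$. In particular $\Theta\alpha_i\neq-\alpha_i$. It suffices to show that $i\in X$ and $E_i,F_i\in A$.

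Let $v$ be a lowest weight vector of weight $\nu=-N\varpi_j$. Then $(\Theta\nu,\alpha_i)<0$, so $E_i$ is injective on $\V'_{\Theta\nu}$. By Lemma \ref{lem:min}(2) there is $f$ of weight $\Theta\nu+\alpha_i$ with $f(E_ikv)\neq0$, and only the terms with $|b|=0$ and $|a|\in\{0,\alpha_i\}$ can occur in $\ell(f,v)$. By \eqref{eq:anti} we have $f(kv)=0$. Hence $\ell(f,v)$ is a nonzero multiple of $F_iK_{-\nu-\Theta\nu}$, and $F_i\in A$.

Now let $f$ be a lowest functional of weight $\mu=-N\varpi_j$. The map $F_i:\V_{\Theta\mu+\alpha_i}\to\V_{\Theta\mu}$ is surjective. By Lemma \ref{lem:min}(3) there is $v$ of weight $\Theta\mu+\alpha_i$ with $f(kF_iv)\neq0$. Again $f(kv)=0$, so $\ell(f,v)$ is a nonzero multiple of $E_iK_i^{-1}K_{-\mu-\Theta\mu}$. Hence $E_iK_i^{-1}\in A$. The relation
\begin{align*}
 E_iK_i^{-1}F_i-q_i^2F_iE_iK_i^{-1}=q_i^2\,\frac{1-K_i^{-2}}{q_i-q_i^{-1}}
\end{align*}
shows that $K_i^{-2}\in B$. By \eqref{eq:cartan} we get $i\in X$, and then $E_i\in A$.
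\end{proof}

\subsection{Leading terms}
Put $\deg\mu=\hght(\mu-\Theta\mu)$ for $\mu\in\Q P$. Then $\deg\Theta\mu=-\deg\mu$. By Lemma \ref{lem:X} we have $\deg\alpha_i=0$ for $i\in X$ and $\deg\alpha_i>0$ for $i\notin X$. We use $\deg$ to grade $U$ and its modules. Let $k_\Theta$ be the sum of the components $\V_\nu\to\V'_{\Theta\nu}$ of $k$.

\begin{lem}\label{lem:tri}
If $(\mu,\nu)\in\supp k^{(n)}$, then $\deg\mu+\deg\nu\ge0$, with equality only for $\mu=\Theta\nu$. The map $k_\Theta$ is invertible.
\end{lem}
\begin{proof}
By Lemma \ref{lem:min}(1) we can write $\mu=\Theta\nu'+\beta$ and $\nu=\nu'+\gamma$ with $\beta,\gamma\in Q^+$. Then $\deg\mu+\deg\nu=\deg\beta+\deg\gamma\ge0$. In the case of equality we have $\beta,\gamma\in Q_X$, so $\mu-\Theta\nu=\beta-\gamma$ is fixed by $\Theta$. By \eqref{eq:anti} it is also negated by $\Theta$, so it is zero.

Expand $\det k^{(n)}$ in weight bases. The weights of a module add up to zero. So in each nonzero term the numbers $\deg\mu+\deg\nu$ add up to zero, and hence all of them vanish. Thus $k$ and $k_\Theta$ have the same determinant on $V^{\ot n}$.
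\end{proof}

\begin{lem}\label{lem:sym}
Let $b_-$ and $b_+$ be the homogeneous components of lowest and highest degree of a nonzero element $b\in B$. Then $\deg b_-=-\deg b_+$.
\end{lem}
\begin{proof}
Say that a linear map $\V_\nu\to\V'_\mu$ has defect $\deg\mu+\deg\nu$. By Lemma \ref{lem:tri} all components of $bk$ have defect $\ge\deg b_-$, and the part of this defect is $b_-k_\Theta$. Similarly all components of $kb$ have defect $\ge-\deg b_+$, and the part of this defect is $k_\Theta b_+$. Both parts are nonzero, because $U$ acts faithfully on $\V$ and $\V'$. The claim follows from $bk=kb$.
\end{proof}

\begin{lem}\label{lem:borel}
One has $B\cap U^+U^0=\cM_X^+U^0_\Theta$.
\end{lem}
\begin{proof}
Let $b\in B\cap U^+U^0$. By Lemma \ref{lem:sym} it is homogeneous of degree $0$, so $b=\sum_\lambda x_\lambda K_\lambda$ with $x_\lambda\in\cM_X^+$. Fix $\lambda$ with $x_\lambda\neq0$ and a maximal weight $\gamma$ of $x_\lambda$. Let $\phi$ be a functional on $U^+U^0$ which is supported on $U^+_\gamma K_\lambda$ and satisfies $\phi(b)=1$. Then $K_{\gamma+\lambda}=(\id\ot\phi)\Delta(b)\in B$. As $\gamma\in Q_X$, we get $\lambda\in P^\Theta$. The other inclusion holds by Lemma \ref{lem:X}.
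\end{proof}

\begin{lem}\label{lem:tau}
The map $\tau=-w_X\Theta$ is a diagram automorphism. It satisfies $\tau^2=\id$ and $\alpha_{\tau(j)}=-w_X\alpha_j$ for $j\in X$.
\end{lem}
\begin{proof}
As $\Theta$ fixes the $\alpha_j$ with $j\in X$, it commutes with $w_X$. Hence $\tau$ is an orthogonal involution which agrees with $-w_X$ on $Q_X$.

Let $v$ be a lowest weight vector of weight $\nu=-N\varpi_l$, where $l\in I$, and let $x\in\cM_Xv$ be a nonzero vector of weight $w_X\nu$. Then $\sF_bx=0$ unless $|b|\in Q_X$. So for every $f$ all components of $\ell(f,x)$ have degree $\le0$. By Lemma \ref{lem:sym} they have degree $0$, and \eqref{eq:ell} gives $E_ikx=0$ for $i\notin X$. For $j\in X$ we have $E_jkx=kE_jx=0$. Hence the component $k_\Theta x\neq0$ of $kx$ is a highest weight vector, and its weight $\Theta w_X\nu=N\tau(\varpi_l)$ is dominant.

Thus $\tau$ preserves the dominant cone. It therefore maps each $\alpha_i$ to $r\alpha_{i'}$ for some $i'\in I$ and some rational $r>0$. As $r^2$ is a quotient of two of the numbers $2,4,6$, we have $r=1$.
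\end{proof}

\subsection{The generators $B_i$}
\begin{prop}\label{prop:Bi}
For each $i\notin X$ the algebra $B$ contains exactly one element of $F_i+U^+K_i^{-1}$. This element lies in $A$ and has the form \eqref{eq:Bi}, where $c_i\neq0$ and where $s_i=0$ unless $i\in\Ins$. Moreover, $y=T_{w_X}(E_{\tau(i)})$ satisfies
\begin{align}\label{eq:coprod}
 (\Delta(y)-y\ot1)(K_i^{-1}\ot1)\in\cM_X^+U^0_\Theta\ot U .
\end{align}
\end{prop}
\begin{proof}
By Lemma \ref{lem:borel} we have $B\cap U^+K_i^{-1}=0$, which gives uniqueness. Let $f_0$ be a lowest functional of weight $\mu=-N\varpi_i$ and put $f=f_0\circ F_i$. Then $f$ has weight $\mu+\alpha_i$ and $f\circ E_j=\delta_{ij}[N]_if_0$. Choose $v$ of weight $\Theta\mu$ with $f_0(kv)\neq0$. Only $|a|\in\{0,\alpha_i\}$ occurs in $\ell(f,v)$. By Lemma \ref{lem:min}(3), the case $|a|=\alpha_i$ occurs only with $|b|=0$. Multiplying $\ell(f,v)$ by a scalar and by $K_{\mu+\Theta\mu}$, we obtain an element
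\begin{align*}
 B_i=F_i+\sum_\gamma y_\gamma K_i^{-1}\in A,\qquad y_\gamma\in U^+_\gamma .
\end{align*}
If $y_\gamma\neq0$, then $(\mu+\alpha_i,\Theta\mu-\gamma)$ lies in the support, and \eqref{eq:anti} gives
\begin{align}\label{eq:gamma}
 \Theta(\gamma+\alpha_i)=-(\gamma+\alpha_i).
\end{align}
In particular, the scalar $s_i=y_0$ vanishes unless $i\in\Ins$.

The element $\Delta(B_i)-B_i\ot K_i^{-1}-1\ot F_i$ lies in $(B\cap U^+U^0)\ot U$. By Lemma \ref{lem:borel} and a comparison of weights, each $y_\gamma$ satisfies \eqref{eq:coprod}. Assume that $\gamma\neq0$ and $y_\gamma\neq0$. The term $K_{\gamma-\alpha_i}\ot y_\gamma$ shows that $\gamma-\alpha_i\in P^\Theta$. With \eqref{eq:gamma} we get $\gamma=-\Theta\alpha_i=w_X\alpha_{\tau(i)}$. Let $r_j$ be the skew derivation of \cite[1.2.13]{Lus94}. The terms $r_j(y_\gamma)K_jK_i^{-1}\ot E_j$ show that $r_j(y_\gamma)=0$ for all $j\in X$, because $\gamma\notin Q_X$.

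The common kernel of the $r_j$, $j\in X$, in $U^+_\gamma$ is the orthogonal complement of $\sum_{j\in X}U^+_{\gamma-\alpha_j}E_j$ for Lusztig's nondegenerate form. By the PBW theorem its dimension is at most the number of ways to write $\gamma$ as a sum of positive roots outside $Q_X$. This number is one, as $\gamma$ is a root in $\alpha_{\tau(i)}+Q_X$. The kernel contains $y$ by \cite[Proposition 38.1.6]{Lus94}, since $T_j^{-1}(y)\in U^+$ for all $j\in X$. Hence $y_\gamma=c_iy$. Finally, $c_i\neq0$ by Lemma \ref{lem:sym}.
\end{proof}

For a word $J=(j_1,\dots,j_m)$ in $I$ put $F_J=F_{j_1}\cdots F_{j_m}$, $B_J=B_{j_1}\cdots B_{j_m}$ and $\alpha_J=\sum_l\alpha_{j_l}$. Fix a set $\cJ$ of words such that the $F_J$, $J\in\cJ$, form a basis of $U^-$. We have
\begin{align}\label{eq:filt}
 B_J\in F_J+\sum_{\beta<\alpha_J}U^+U^0U^-_{-\beta}.
\end{align}
Hence $\{B_J\mid J\in\cJ\}$ is a basis of $U$ as a left $U^+U^0$-module.

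\begin{prop}\label{prop:basis}
One has $B=\Bcs=\Bmin(k)U^0_\Theta$, and $\{B_J\mid J\in\cJ\}$ is a basis of $B$ as a left $\cM_X^+U^0_\Theta$-module.
\end{prop}
\begin{proof}
We know that $\Bcs\subseteq A\subseteq B$. Write a nonzero $b\in B$ as $b=\sum_{J\in\cJ}m_JB_J$ with $m_J\in U^+U^0$. Choose $J$ with $m_J\neq0$ and $\alpha_J$ maximal. Define a functional $\phi$ on $U$ by $\phi(xF_{J'})=\varepsilon(x)\delta_{JJ'}$ for $x\in U^+U^0$ and $J'\in\cJ$. By \eqref{eq:filt} and the formula for $\Delta(F_i)$ we have $(\id\ot\phi)\Delta(b)=m_J$. So $m_J\in B\cap U^+U^0=\cM_X^+U^0_\Theta$. Now replace $b$ by $b-m_JB_J$ and use induction on the number of nonzero coefficients.
\end{proof}

We call $(X,\tau,\bc,\bs)$ the \emph{type} of $k$. By \eqref{eq:cartan} and Proposition \ref{prop:Bi}, the type can be read off from the algebra $\Bmax(k)$.

\subsection{Admissibility}
\begin{prop}\label{prop:adm}
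The type of $k$ is admissible.
\end{prop}
\begin{proof}
Condition (A3) is part of Proposition \ref{prop:Bi}. For each of the other conditions we show that its failure contradicts \eqref{eq:cartan}.

\emph{Condition} (A1). Suppose that $i,j$ violate it, and put $p=q_i=q_j$. Then $B_i=F_i+c_iY$ with $Y=(E_jE_i-p^{-1}E_iE_j)K_i^{-1}$. With $G=E_iK_i^{-1}K_j^{-1}$ and $H=(K_j^{-1}-K_i^{-2}K_j^{-1})/(p-p^{-1})$, the defining relations of $U$ give
\begin{align*}
 YF_i&=p^2F_iY+pE_j,& YF_j&=p^{-1}F_jY-p^{-1}G,\\
 GF_i&=pF_iG+pH,& YG&=pGY.
\end{align*}
Moving $Y$ and $G$ to the right, we obtain
\begin{align*}
 B_i^2F_j-[2]_iB_iF_jB_i+F_jB_i^2=c_i\big(pE_jF_j-p^{-1}F_jE_j+[2]_iH\big).
\end{align*}
As $\cM_X\subseteq B$, it follows that $K_i^{-2}K_j^{-1}\in B$. But $\Theta(2\alpha_i+\alpha_j)=-(2\alpha_i+\alpha_j)$.

\emph{Condition} (A2). Let $i\in\Ieq$ and $j=\tau(i)$. Then $B_i=F_i+c_iE_jK_i^{-1}$ and $B_j=F_j+c_jE_iK_j^{-1}$, so
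\begin{align*}
 (q_i-q_i^{-1})[B_i,B_j]=c_iK_jK_i^{-1}-c_jK_iK_j^{-1}+(c_j-c_i)K_i^{-1}K_j^{-1}.
\end{align*}
The first two terms on the right lie in $B$, while $K_i^{-1}K_j^{-1}$ does not. Hence $c_i=c_j$.

\emph{Condition} (A4). Let $i,j\in\Ins$ be distinct and put $B_l^0=F_l+c_lE_lK_l^{-1}$ for $l=i,j$. Then $\Delta(B^0_l)=B^0_l\ot K_l^{-1}+1\ot B^0_l$. Define an algebra homomorphism
\begin{align*}
 \delta:\F\langle x_i,x_j\rangle\to\F\langle x_i,x_j\rangle\ot U,\qquad \delta(x_l)=x_l\ot K_l^{-1}+1\ot B_l^0 .
\end{align*}
The first tensor factors of $D=\delta(p_{ij})-p_{ij}\ot K_{-\lambda_{ij}}$ are combinations of words of weight $<\lambda_{ij}$. These words remain linearly independent under $x_l\mapsto B^0_l$, by \eqref{eq:filt} and because $U^-$ has no relations in these weights. By \eqref{eq:iSerre} this substitution sends $D$ to zero. Hence $D=0$. Substituting $x_l\mapsto s_l$ instead, we get
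\begin{align*}
 p_{ij}(B_i,B_j)=p_{ij}(s_i,s_j)K_{-\lambda_{ij}} .
\end{align*}
As $\Theta\lambda_{ij}=-\lambda_{ij}$, this forces $p_{ij}(s_i,s_j)=0$.
\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop:unique}
Let $k':V\to V''$ be a second invertible solution of the same type as $k$. Then $\psi=k'k^{-1}:V'\to V''$ is an isomorphism of $U$-modules.
\end{prop}
\begin{proof}
By Lemma \ref{lem:tri} the map $k$ sends the part of $V$ of degree $\le m$ into the part of $V'$ of degree $\ge-m$. These spaces have the same dimension because $k_\Theta$ is invertible, so $k$ maps the first onto the second. The same holds for $k'$. Hence all homogeneous components of $\psi$ have degree $\ge0$. Moreover, $\psi$ commutes with $B$.

Let $\varphi:V'\to V''$ be any nonzero map with these two properties, and let $\varphi_m$ be its component of lowest degree. Taking the terms of lowest degree in $\varphi B_i=B_i\varphi$ shows that $\varphi_m$ commutes with $F_i$ for all $i\in I$. So every nonzero weight component of $\varphi_m$ is a lowest weight vector of the finite dimensional module $\Hom(V',V'')$, and its weight $\beta$ is antidominant. As $\varphi$ commutes with $U^0_\Theta$, we have $\Theta\beta=-\beta$. Hence $0\le m=2\hght\beta$, which forces $\beta=0$. Thus $m=0$, and $\varphi_0$ is a lowest weight vector of weight zero, that is, a $U$-module homomorphism.

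It follows that $\psi_0$ is $U$-linear. If $\psi-\psi_0$ were nonzero, it would have the same two properties and lowest degree $m>0$, which is impossible.
\end{proof}

\section{Universal K-matrices and braided module categories}\label{sec:class}
We now apply Section \ref{sec:type} to universal K-matrices and show that all admissible data occur. The classification of braidings then follows formally.

\subsection{The type of a universal K-matrix}
\begin{lem}\label{lem:utype}
Let $\cK$ be a universal K-matrix with twist $\sigma$. The type $(X,\tau,\bc,\bs)$ of $\cK_V$ is the same for all faithful $V$. Moreover,
\begin{align*}
 \Bmax(\cK)=\Bcs=\Bmin(\cK)U^0_\Theta\qquad\text{and}\qquad\sigma=\tau\tau_0 .
\end{align*}
\end{lem}
\begin{proof}
Let $V$ be faithful, let $W$ be arbitrary, and let $\Theta$ be the involution of $\cK_V$. As $\cK_{V\oplus W}=\cK_V\oplus\cK_W$, we have
\begin{align*}
 \Bmin(\cK_V)\subseteq\Bmax(\cK_{V\oplus W})\subseteq\Bmax(\cK_V).
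\end{align*}
By Lemma \ref{lem:min}(2) the first algebra contains elements $K_\lambda$ whose weights $\lambda$ span $\Q P^\Theta$. Hence $\cK_{V\oplus W}$ has the same involution $\Theta$. By Proposition \ref{prop:basis} the second inclusion is then an equality. This proves all claims except the last.

Let $W=V(\lambda)$ be simple of highest weight $\lambda$. By Lemma \ref{lem:tri} for $\cK_{V\oplus W}$, the map $\Theta=w_Xw_0\tau_0\tau$ sends the weights of $V(\lambda)$ onto those of $V(\lambda)^\sigma\cong V(\sigma^{-1}\lambda)$. Hence $\sigma^{-1}\lambda=\tau_0\tau\lambda$ for all dominant $\lambda$.
\end{proof}

\subsection{Existence for all admissible data}
We use the following result. It is \cite[Corollary 7.7, Theorem 9.5]{BK19} for Satake diagrams and \cite[Section 4]{RV20} in general; see also \cite[Theorem 8.8]{AV22}. For $X=I$ one can take the inverse of the ribbon element.

\begin{thm}\label{thm:BK}
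Let $(X,\tau)$ be a generalized Satake diagram. Then $\tau_0(X)=X$. For some $\bc^0\in(\F^\times)^{I\setminus X}$ there is a universal K-matrix with twist $\tau\tau_0$ which commutes with $B_{\bc^0,\mathbf 0}$ and has the form $\mathfrak{X}\,\xi\,T_{w_X}^{-1}T_{w_0}^{-1}$. Here $\mathfrak X\in1+\prod_{\beta>0}U^+_\beta$, the operator $\xi$ acts on each weight space by a nonzero scalar, and the $T_w$ are Lusztig's braid group operators on modules.
\end{thm}

This K-matrix sends a vector of weight $\nu$ in $V$ to a vector with unique minimal weight $-w_X\tau\nu$ in $V^{\tau\tau_0}$. By Lemma \ref{lem:min}(2) and Proposition \ref{prop:Bi} its type is therefore $(X,\tau,\bc^0,\mathbf 0)$.

\begin{prop}\label{prop:exist}
Every admissible datum $(X,\tau,\bc,\bs)$ is the type of a universal K-matrix.
\end{prop}
\begin{proof}
Start with $\cK$ of type $(X,\tau,\bc^0,\mathbf 0)$.

\emph{Step 1: conjugation.} Let $t:P\to\F^\times$ be a homomorphism which is trivial on $Q_X$. It acts on all modules, and $t\ot t$ commutes with $\Rm$. So $t\cK t^{-1}$ is a universal K-matrix, and its type is obtained by replacing $c_i^0$ by $t(\alpha_i+\alpha_{\tau(i)})c_i^0$. Both $\bc$ and $\bc^0$ satisfy (A2), and $\F$ is algebraically closed. We may therefore assume that $c_i^0c^0_{\tau(i)}=c_ic_{\tau(i)}$ for all $i\notin X$, and that $c^0_i=c_i$ if $\tau(i)=i$ or $i\in\Ieq$.

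The lattice $Q\cap P^\Theta$ is the direct sum of $Q_X$ and of the groups $\mathbb{Z}(\alpha_{\tau(i)}-\alpha_i)$, one for each two-element $\tau$-orbit in $I\setminus X$. Hence there is a homomorphism $\zeta:P^\Theta\to\F^\times$ with
\begin{align*}
 \zeta|_{Q_X}=1,\qquad\zeta(\alpha_{\tau(i)}-\alpha_i)=c_i/c_i^0\quad\text{for all }i\notin X.
\end{align*}

\emph{Step 2: a presentation.} Put $B=B_{\bc^0,\mathbf 0}$ and denote its generators by $B_i^0$, $i\in I$. Let $\tilde B$ be generated by the algebra $\cM_X^+U^0_\Theta$ and symbols $x_i$, $i\in I$, subject to
\begin{align*}
 K_\lambda x_i=q^{-(\lambda,\alpha_i)}x_iK_\lambda,\qquad [E_j,x_i]=\delta_{ij}\frac{K_j-K_j^{-1}}{q_j-q_j^{-1}}\qquad(\lambda\in P^\Theta,\ j\in X).
\end{align*}
These relations hold for $x_i=B^0_i$. For the second relation and $i\notin X$, note that the commutator lies in $B\cap U^+K_i^{-1}=0$. For $i\neq j$ we choose an element
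\begin{align*}
 \rho_{ij}=S_{ij}(x_i,x_j)-\sum_{\alpha_J<\lambda_{ij}}m_Jx_J,\qquad m_J\in\cM_X^+U^0_\Theta,
\end{align*}
in the kernel of $\tilde B\to B$. If $i,j\in\Ins$, we take $\rho_{ij}=p_{ij}$. Otherwise we expand $S_{ij}(B^0_i,B^0_j)$ in the basis of Proposition \ref{prop:basis}; only words with $\alpha_J<\lambda_{ij}$ occur, by \eqref{eq:filt}. By induction on the length of words, the quotient of $\tilde B$ by all $\rho_{ij}$ is spanned over $\cM_X^+U^0_\Theta$ by the $x_J$ with $J\in\cJ$. By Proposition \ref{prop:basis} this quotient is $B$.

\emph{Step 3: a character.} By (A3) there is a character $\chi$ of $\tilde B$ with
\begin{align*}
 \chi(K_\lambda)=\zeta(\lambda),\qquad\chi(E_j)=0,\qquad\chi(x_i)=s_i .
\end{align*}
We claim that $\chi(\rho_{ij})=0$. Conjugation by $K_\lambda$, $\lambda\in P^\Theta$, multiplies $\rho_{ij}$ by $q^{-(\lambda,\lambda_{ij})}$. So we may assume that $\Theta\lambda_{ij}=-\lambda_{ij}$. If one of $i,j$ lies in $\Ins$, then both do, and $\chi(\rho_{ij})=p_{ij}(s_i,s_j)=0$ by (A4).

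Assume now that $i,j\notin\Ins$, so that $s_i=s_j=0$. Reducing $\Theta\lambda_{ij}=-\lambda_{ij}$ modulo $Q_X$ shows that $Z=X\cup\{i,j\}$ is $\tau$-stable. Hence $B_i^0$, $B^0_j$ and the coefficients $m_J$ lie in $\cM_Z$. If $\tau$ fixes $Z\setminus X$ pointwise, then $Q_Z\cap P^\Theta=Q_X$. Otherwise $j=\tau(i)\notin X$, and $\Theta\lambda_{ij}=-\lambda_{ij}$ forces $a_{ij}=0$ and $w_X\alpha_j=\alpha_j$, so that $i\in\Ieq$. In both cases $\zeta$ is trivial on $Q_Z\cap P^\Theta$. Therefore $\chi$ agrees with the composition of $\tilde B\to B$ and $\varepsilon$ on $x_i$, $x_j$ and all $m_J$. This proves the claim, and $\chi$ descends to $B$.

\emph{Step 4: twisting.} As $\Km_{\cK_V}\in B\ot\Hom(V,V^{\tau\tau_0})$, we can define
\begin{align*}
 \cK^\chi_V=(\chi\ot\id)(\Km_{\cK_V}).
\end{align*}
By Lemma \ref{lem:formal}(2) this is a universal K-matrix. By Lemma \ref{lem:formal}(3) it commutes with the right coideal subalgebra $(\chi\ot\id)\Delta(B)$. For $i\notin X$ and $y=T_{w_X}(E_{\tau(i)})$, formula \eqref{eq:coprod} gives
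\begin{align*}
 (\chi\ot\id)\Delta(B^0_i)=s_iK_i^{-1}+F_i+c_i^0\,\zeta(w_X\alpha_{\tau(i)}-\alpha_i)\,yK_i^{-1}=B_i .
\end{align*}
Finally, let $v$ be a lowest weight vector of weight $\nu$, and let $f$ have weight $\mu$. Then $f(\cK^\chi v)=\chi(\ell(f,v))$, where $\ell$ is formed with $\cK$. By Lemma \ref{lem:min}(2) this vanishes unless $\mu\ge\Theta\nu$, and for $\mu=\Theta\nu$ it equals $\zeta(-\nu-\Theta\nu)f(\cK v)$. Hence $\cK^\chi$ has the same involution $\Theta$ as $\cK$. By Proposition \ref{prop:Bi} its type is $(X,\tau,\bc,\bs)$.
\end{proof}

\subsection{The classification}
A character of $P/Q$ acts on each simple module by its value on the highest weight.

\begin{thm}\label{thm:class}
\begin{enumerate}
\item The type defines a surjection from the set of all universal K-matrices onto the set of admissible data. The group $\Hom(P/Q,\F^\times)$ acts simply transitively on each fibre. A K-matrix of type $(X,\tau,\bc,\bs)$ has twist $\tau\tau_0$.
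\item Let $V,V'\in\Oint$ with $V$ faithful. A linear map $k:V\to V'$ is an invertible solution of \eqref{eq:RE} if and only if $k=\psi\circ\cK_V$ for a universal K-matrix $\cK$, with some twist $\sigma$, and a $U$-module isomorphism $\psi:V^\sigma\to V'$. The type of $\cK$ is determined by $k$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) In view of Lemma \ref{lem:utype} and Propositions \ref{prop:adm} and \ref{prop:exist}, it remains to describe the fibres. Let $\cK$ and $\cK'$ have the same type. By Proposition \ref{prop:unique} the natural family $z_V=\cK'_V\cK_V^{-1}$ is $U$-linear for faithful $V$, and hence for all $V$. So it acts on the simple module of highest weight $\lambda$ by a scalar $z(\lambda)$. The relation $\cK_{V\ot W}=\cK_V*\cK_W$ gives $z_{V\ot W}=z_V\ot z_W$. Hence $z(\lambda+\mu)=z(\lambda)z(\mu)$. For regular $\lambda,\mu$ this also equals $z(\lambda+\mu-\alpha_i)$, because $V(\lambda+\mu-\alpha_i)$ occurs in $V(\lambda)\ot V(\mu)$. Thus $z$ is a character of $P/Q$. Conversely, multiplication by such a character preserves universal K-matrices and their types.

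(2) The maps $\psi\circ\cK_V$ are invertible solutions by Lemma \ref{lem:univ} and the naturality of $\Rm$, and they have the type of $\cK$. Conversely, given $k$, Propositions \ref{prop:adm} and \ref{prop:exist} provide a universal K-matrix of the same type, and Proposition \ref{prop:unique} provides $\psi$.
\end{proof}

In particular, if $V$ is simple and faithful, then the invertible solutions $V\to V'$, taken up to scalars, correspond bijectively to the admissible data with $V^{\tau\tau_0}\cong V'$.

For an admissible datum put $\Bcs^{\min}=\Bmin(\cK)$, where $\cK$ is any universal K-matrix of this type. By Theorem \ref{thm:class}(1) this does not depend on the choice of $\cK$. The quasitriangular right coideal subalgebras of $U$ are therefore exactly those which lie between $\Bcs^{\min}$ and $\Bcs$ for some admissible datum.

\subsection{Braided module categories}
Let $\Gamma$ be a group of diagram automorphisms. The equivariantization $\Oint^\Gamma$ is the category of $U\rtimes\Gamma$-modules which restrict to objects of $\Oint$. Let $B\subseteq U$ be a right coideal subalgebra, and consider either all $B$-modules $M$ or the finite dimensional ones. By \cite[Definition 2.1]{Kol20}, a braiding over $\Oint^\Gamma$ is a family of $B$-module automorphisms $e_{M,V}$ of $M\ot V$, natural in $M$ and in $V\in\Oint^\Gamma$, such that
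\begin{align}
 e_{M\ot V,W}&=\Rm_{32}(e_{M,W})_{13}\Rm_{23},\label{eq:e1}\\
 e_{M,V\ot W}&=e_{M\ot V,W}\,(e_{M,V})_{12}.\label{eq:e2}
\end{align}

\begin{thm}\label{thm:braided}
\begin{enumerate}
\item The category of all $B$-modules admits a braiding over $\Oint^\Gamma$ if and only if $\Bcs^{\min}\subseteq B\subseteq\Bcs$ and $\tau\tau_0\in\Gamma$ for some admissible datum. This datum is unique, $BU^0_\Theta=\Bcs$, and the braidings correspond bijectively to the $|P/Q|$ universal K-matrices of this type.
\item Assume that the finite dimensional $B$-modules admit a braiding over $\Oint^\Gamma$. Then $B\subseteq\Bcs$ and $\tau\tau_0\in\Gamma$ for some admissible datum, and $B$ and $\Bcs$ have the same image in $\End(W)$ for every $W\in\Oint$.
\item For an admissible datum, the finite dimensional $\Bcs$-modules admit a braiding over $\Oint^\Gamma$ if and only if $\tau\tau_0\in\Gamma$.
\end{enumerate}
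\end{thm}
\begin{proof}
Let $\cK$ be a universal K-matrix with twist $\sigma\in\Gamma$ such that $\Bmin(\cK)\subseteq B\subseteq\Bmax(\cK)$. For $V\in\Oint^\Gamma$ the map $\sigma^{-1}:V^\sigma\to V$ is $U$-linear. Let $e_{M,V}$ be the action of
\begin{align}\label{eq:e}
 (1\ot\sigma^{-1})\,\Km_{\cK_V}\in B\ot\End(V).
\end{align}
This family is natural. By Lemma \ref{lem:formal} it is $B$-linear and satisfies \eqref{eq:e1} and \eqref{eq:e2}. As $e_{M,\one}=\id$, the argument of Lemma \ref{lem:univ} shows that $e_{M,V}$ is injective. The two factors in \eqref{eq:e2} commute by naturality in $M$. So naturality for the coevaluation $\one\to V\ot V^*$ gives $m\ot\mathrm{coev}(1)\in\mathrm{im}(e_{M,V})\ot V^*$ for all $m\in M$, and $e_{M,V}$ is surjective. Thus $e$ is a braiding, and it restricts to finite dimensional modules.

Conversely, let $e$ be a braiding on either category. Evaluating $e_{\one,-}$ on modules induced from $U$ to $U\rtimes\Gamma$, we can write uniquely $e_{\one,V}=\sum_{\gamma\in\Gamma}\gamma^{-1}\cK^\gamma_V$ with families $\cK^\gamma_V:V\to V^\gamma$ which are natural on $\Oint$. Relations \eqref{eq:e1} and \eqref{eq:e2} for $M=\one$ and induced modules give
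\begin{align*}
 \cK^\gamma_V*\cK^{\gamma'}_W=\delta_{\gamma\gamma'}\,\cK^\gamma_{V\ot W}\qquad\text{for all }V,W\in\Oint .
\end{align*}
Choose $\sigma$ with $\cK^\sigma\neq0$. Taking $W=\one$ and $\gamma'=\sigma$ shows that $\cK^\sigma_\one=1$ and that $\cK^\gamma=0$ for $\gamma\neq\sigma$. So $\cK=\cK^\sigma$ is a universal K-matrix, and it commutes with $B$. If $(X,\tau,\bc,\bs)$ is its type, then $B\subseteq\Bcs$ and $\tau\tau_0=\sigma\in\Gamma$. By \eqref{eq:e1} for $M=\one$, the map $e_{W,V}$ is the action of $(1\ot\sigma^{-1})\Km_{\cK_V}$ whenever $W,V\in\Oint^\Gamma$.

(1) Suppose that $e$ is defined on all $B$-modules. Naturality for the maps $B\to M$, $b\mapsto bm$, shows that $e_{M,V}$ is the action of an element of $B\ot\End(V)$ which does not depend on $M$. As $U$ acts faithfully on the sum of all $W\in\Oint^\Gamma$, this element is \eqref{eq:e}. Hence $\Bcs^{\min}\subseteq B$, and $e$ is the braiding attached to $\cK$. By Lemma \ref{lem:min}(2) and \eqref{eq:cartan} the weights $\lambda$ with $K_\lambda\in B$ span $\Q P^\Theta$. So $B$ determines $\Theta$, the algebra $BU^0_\Theta=\Bcs$, and hence the datum. The number of braidings follows from Theorem \ref{thm:class}(1).

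(2) By naturality in $M$, every $B$-submodule of an object of $\Oint^\Gamma$ is stable under $\Bcs^{\min}$. Let $W\in\Oint^\Gamma$ and apply this to the image of $B$ in $\End(W)\cong W^{\oplus\dim W}$. It follows that this image contains the image of $\Bcs^{\min}$. The latter contains the image of $U^0_\Theta$, because the $K_\lambda\in\Bcs^{\min}$ separate the joint eigenspaces of $U^0_\Theta$. So it is the image of $\Bcs$. Every object of $\Oint$ is a direct summand of such a $W$, which proves (2).

(3) Sufficiency was shown above. Conversely, (2) provides an admissible datum $(X',\tau',\bc',\bs')$ with $\tau'\tau_0\in\Gamma$ such that $\Bcs\subseteq B_{\bc',\bs'}$ and both algebras have the same images. A universal K-matrix $\cK$ of type $(X,\tau,\bc,\bs)$ then commutes with $B_{\bc',\bs'}$. Hence $B_{\bc',\bs'}\subseteq\Bmax(\cK)=\Bcs$, and the two data coincide.
\end{proof}

\begin{rema}\label{rem:scope}
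The interval between $\Bcs^{\min}$ and $\Bcs$ cannot be avoided. For $X=I$ one has $\Bcs=U$, while $\Bcs^{\min}$ is generated by the matrix coefficients of $\Rm_{21}\Rm$. These are locally finite for the right adjoint action, so they generate a proper subalgebra of $U$. Thus part (ii) of the conjecture holds after multiplication by $U^0_\Theta$, and it holds literally for the maximal quasitriangular coideal subalgebras. In part (i), proportionality is understood after identifying $V^\sigma$ with $V'$ by $\psi$.

For the finite dimensional modules over an arbitrary coideal subalgebra we have proved only the density statement in Theorem \ref{thm:braided}(2). We make no claim about singular solutions of \eqref{eq:RE} or about solutions with a spectral parameter.
\end{rema}

\end{document}
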